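# The dual Minkowski problem for positive indices without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $q>0$ and in every dimension, each measure on the sphere satisfying the subspace mass inequality is the $q$-th dual curvature measure of a convex body containing the origin. No symmetry or regularity is assumed. For $0<q\le1$ this gives a necessary and sufficient condition. The inequality is sharp for $q<n$, and for $n\ge3$ the origin must be allowed on the boundary. The proof also solves the Musielak–Orlicz–Gauss image problem for increasing $G$ of power growth and logarithmic $\Psi$, and the subcritical $L_p$ dual Minkowski problem for $p<0$ and $q\ge n-1$.

## 1. Introduction

Let $n\ge2$, let $B$ be the unit ball of $\mathbb R^n$, and let $S=S^{n-1}$. Write $\mathcal K_o$ for the compact convex sets with nonempty interior that contain the origin $o$, possibly on the boundary. Let $h_K,\rho_K,\nu_K,S_K$ be the support function, radial function, Gauss map and surface area measure of $K$. The map $\alpha_K(\xi)=\nu_K(\rho_K(\xi)\xi)$ is defined almost everywhere on $\{\rho_K>0\}$. For $q>0$, the $q$-th dual curvature measure [HLYZ, BF] is
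$$
\widetilde C_q(K,\omega)=\frac1n\int_{\alpha_K^{-1}(\omega)}\rho_K^q\,d\xi=\frac1n\int_{\nu_K^{-1}(\omega)}(x\cdot\nu_K(x))\,|x|^{q-n}\,d\mathcal H^{n-1}(x).\tag{1}
$$

The *dual Minkowski problem* of Huang, Lutwak, Yang and Zhang [HLYZ] asks which measures have this form. It is the model case of the Musielak–Orlicz–Gauss image problem of Huang, Xing, Ye and Zhu [HXYZ]. They solve their problem when the function $G$ defining the dual volume is decreasing, which corresponds to $q\le0$. The increasing case corresponds to $q>0$. There the natural condition is the *subspace mass inequality*
$$
\frac{\mu(L\cap S)}{\mu(S)}<\min\Big\{\frac{\dim L}{q},\,1\Big\}.\tag{2}
$$
Throughout, $\mu$ is a nonzero finite Borel measure on $S$, and a *proper* subspace is a linear subspace $L$ with $0<\dim L<n$.

### Previous results

- The problem is solved for $q=0$ by Aleksandrov and for $q<0$ by Zhao [Z1].
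- For $0<q<n$, an even measure has an origin-symmetric solution if and only if (2) holds for all proper $L$ [HLYZ, Z2, BHP, BLYZZ]. The even case $q=n$ is solved in [BLYZ].
- Shan [Sh] and Böröczky, Mui and Zhang [BMZ] replaced evenness by invariance under a group with no nonzero fixed vector. In that setting [BMZ] proves that (2), for invariant $L$, is sufficient for every $q>0$.
- Without symmetry, Chen, Li and Zhu [CLZ] proved that (2) is sufficient when $q=n$. Discrete measures with $q=n$ were treated earlier in [Zh, BHZ].
- Without symmetry and for general $q>0$, Chen and Li [CL] solved the planar problem for densities bounded between positive constants. Monahan [M] recently treated discrete measures by a topological method. No priority is claimed here for discrete cases covered by [M].

To my knowledge, for $n\ge3$ and $0<q\ne n$, existence was open even for general smooth positive densities.

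### New results

**Theorem 1.** *Let $q>0$. If $\mu$ satisfies (2) for every proper subspace, then $\mu=\widetilde C_q(K,\cdot)$ for some $K\in\mathcal K_o$.*

In particular, for every $q>0$ and every nonzero $0\le f\in L^1(S)$, the equation
$$h\,(h^2+|\nabla h|^2)^{\frac{q-n}2}\det(\nabla^2h+hI)=f$$
has a weak solution.

Less is needed when $\Omega=\operatorname{supp}\mu$ lies in no closed hemisphere. Say that $K$ is *cut out by* $\Omega$ if
$$K=\{x:x\cdot u\le h_K(u)\text{ for all }u\in\Omega\}.$$
Call $K$ *tight* if it is cut out by the support of $\widetilde C_q(K,\cdot)$. Every body with $o$ in its interior is tight.

Call a proper subspace $L$ *inessential* if there is a vector $v\notin L^\perp$ such that $u\cdot v\le0$ for all $u\in\Omega$ in some neighbourhood of $L\cap S$. Otherwise call it *essential*. For finite $\Omega$, essential means that $\Omega\cap L$ positively spans $L$, as in [BHZ].

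**Theorem 2.** *Let $q>0$. Suppose that $\mu$ is not concentrated on a closed hemisphere and satisfies (2) for every essential subspace. Then $\mu=\widetilde C_q(K,\cdot)$ for a tight $K\in\mathcal K_o$. Moreover, $o\in\operatorname{int}K$ if*
$$\limsup_{r\to0}\ r^{-1}\mu\big(\{u:|u-u_0|<r\}\big)>0\quad\text{for every }u_0\in\operatorname{supp}\mu .$$

The last condition holds for finitely supported measures, and for planar densities bounded below by a positive constant.

**Corollary 3.** *Let $0<q\le1$. Then $\mu$ is the $q$-th dual curvature measure of a tight body if and only if $\mu$ is not concentrated on a closed hemisphere.*

Indeed, such a measure satisfies (2) automatically when $q\le 1$, and a set cut out by a subset of a closed hemisphere is unbounded.

For the next result, put $q^*=q/(q-n+1)$ if $q\ge n$, $q^*=(n-1)q/(q-1)$ if $1<q<n$, and $q^*=\infty$ if $q=1$.

**Theorem 4.** *Let $q\ge n-1$ and $-q^*<p<0$. Let $0\le f\in L^m(S)$ be nonzero, where $m>(1+p/q^*)^{-1}$. Then $h_K^{-p}\,d\widetilde C_q(K,\cdot)=f\,du$ for some $K\in\mathcal K_o$.*

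This was known for $q=n$ [CW, BBCY] and under symmetry assumptions [CCL, BKMZ].

These results follow from one statement. A *weight of order $q$* is a Borel function $g$ on $S\times[0,\infty)$, continuous in the second variable, with $\Lambda^{-1}t^q\le g(\xi,t)\le\Lambda t^q$ for some $\Lambda$. Set
$$
V_g(K)=\int_S\int_0^{\rho_K(\xi)}g(\xi,t)\,\frac{dt}t\,d\xi,\qquad C_g(K,\omega)=\int_{\alpha_K^{-1}(\omega)}g(\xi,\rho_K(\xi))\,d\xi .
$$

**Theorem 5.** *Let $g$ be a weight of order $q>0$. Let $g$ and $\mu$ be invariant under a closed, possibly trivial, subgroup $\Gamma\subset O(n)$. Assume one of the following.*

- *(a) $p=0$, and (2) holds for all $\Gamma$-invariant proper subspaces.*
- *(b) $p=0$, $\mu$ is not concentrated on a closed hemisphere, and (2) holds for all $\Gamma$-invariant essential subspaces.*
- *(c) $p$, $q$ and $d\mu=f\,du$ are as in Theorem 4.*

*Then for every $V_0>0$ there are a $\Gamma$-invariant $K\in\mathcal K_o$ and $\tau>0$ with*
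$$V_g(K)=V_0,\qquad h_K^{-p}\,C_g(K,\cdot)=\tau\mu .$$
*If $\mu$ is not concentrated on a closed hemisphere, $K$ is cut out by $\operatorname{supp}\mu$.*

Taking $g=t^q/n$ and dilating $K$ gives Theorems 1, 2 and 4, apart from the last assertion of Theorem 2, which is proved in Section 7.

Now take $g=t\,G_t(\xi,t)\,d\lambda/d\xi$, with $\Psi=\log t$ if $p=0$ and $\Psi=t^p/p$ otherwise. Then $h_K^{-p}C_g(K,\cdot)$ is the Musielak–Orlicz–Gauss image measure of [HXYZ] for the triple $(G,\Psi,\lambda)$. So Theorem 5 solves that problem for these data, in the extended form of [LSYY] that allows $o\in\partial K$.

Section 7 shows that (2) is sharp for $q<n$ and that the origin cannot always be kept in the interior. For $q>1$, condition (2) is not necessary for non-symmetric bodies, as Theorem 2 itself shows. We do not claim a full characterization in that range.

### Method

Solutions are critical points of
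$$\frac1q\log\widetilde C_q(K,S)-\frac1{\mu(S)}\int\log h_K\,d\mu .$$
For $q=n$ the first term is translation invariant, so one can first optimize over translations by convexity [CW, CLZ]. This fails for $q\neq n$.

We use a linking argument instead. It produces approximate solutions, but gives no control on the position of the origin in them. The main new tool is Lemma 7. It compares an arbitrary body, wherever the origin lies in it, with a centred ellipsoid, on average with respect to the body's own dual curvature measure. This yields the missing compactness.

## 2. Preliminaries

Dividing $g$ by $V_0$, we may assume $V_0=1$. The letters $c,C$ denote positive constants that depend only on the data. Put
$$W(K)=\int_K|x|^{q-n}dx=\frac1q\int_S\rho_K^q\,d\xi .$$
Both $V_g(K)$ and $C_g(K,S)$ lie between $cW(K)$ and $CW(K)$. Let $P_K$ be the probability measure on $S$ with density proportional to $g(\xi,\rho_K(\xi))$. Its image under $\alpha_K$ is
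$$\mu_K=C_g(K,\cdot)/C_g(K,S).$$

For $A\in\mathcal K_o$, write its John ellipsoid as $x_A+E$, with $E=E(A)$ centred at $o$. Let $w_A(u)=h_A(u)+h_A(-u)$ be the width. John's theorem and $o\in A$ give
$$
x_A+E\subset A\subset x_A+nE,\qquad A\subset2nE,\qquad 2h_E\le w_A\le2n\,h_{A-x_A}.\tag{3}
$$
If $A$ is $\Gamma$-invariant, so is $E$. We write $a_1\le\dots\le a_n$ for the semi-axes of $E$, and
$$d_k=\log(a_{k+1}/a_k),\qquad D(E)=d_1+\dots+d_{n-1}=\log(a_n/a_1).$$

**Lemma 6** (cf. [BF]). *If $K_j\to K$ in $\mathcal K_o$, then $V_g(K_j)\to V_g(K)$ and $C_g(K_j,\cdot)\to C_g(K,\cdot)$ weakly.*

*Proof.* Let $U$ be the open convex cone generated by $\operatorname{int}K$. If $\xi\notin\overline U$, then $\rho_{K_j}(\xi)\to0=\rho_K(\xi)$. If $\xi\in U$, then $\rho_{K_j}(\xi)\to\rho_K(\xi)>0$. For almost every $\xi\in U\cap S$ the normals at the corresponding boundary points are unique, so $\alpha_{K_j}(\xi)\to\alpha_K(\xi)$. The set $S\cap\partial U$ is null, and dominated convergence applies. ∎

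## 3. Comparison with a centred ellipsoid

**Lemma 7.** *Let $o\in\operatorname{int}K$ and $V_g(K)=1$. There is $r>0$ such that $E=E(K\cap rB)$ satisfies*
$$
\int_S\log^+\frac{h_E}{h_K}\,d\mu_K\le C,\qquad W(E)\ge\frac{c}{\log(3+a_n)}.\tag{4}
$$
*The constants depend only on $n,q,\Lambda$.*

*Proof.* Write $K_t=K\cap tB$, $w_t=w_{K_t}$ and $R=\max_K|x|$. Drop the subscript $K$ from $\rho,\alpha,\nu,P$.

*Step 1.* We show that
$$
\int_{\partial K}w_{|x|}(\nu(x))\,|x|^{q-n}\,d\mathcal H^{n-1}\le CW(K).\tag{5}
$$
The surfaces $\partial K$ and $\partial K_t$ agree in the open ball of radius $t$. By (3) and the formula $\int h_A\,dS_A=n\operatorname{vol}(A)$,
$$
\int_{\partial K\cap\{|x|<t\}}w_{|x|}(\nu(x))\,d\mathcal H^{n-1}\le\int_Sw_t\,dS_{K_t}\le2n^2\operatorname{vol}(K_t).
$$
If $q<n$, multiply by $(n-q)t^{q-n-1}$ and integrate over $t>0$. Fubini's theorem gives (5) with constant $2n^2$.

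If $q\ge n$, the left side of (5) is at most $2n^2R^{q-n}\operatorname{vol}(K)$. Take $y\in K$ with $|y|=R$. Then $\frac34y+\frac14K\subset K\cap\{|x|\ge R/2\}$. Hence $W(K)\ge cR^{q-n}\operatorname{vol}(K)$, and (5) follows.

Since $W(K)$ and $C_g(K,S)$ are comparable, (5) and the change of variables in (1) give
$$
\int_S\frac{w_{\rho(\xi)}(\alpha(\xi))}{h_K(\alpha(\xi))}\,dP(\xi)\le C.\tag{6}
$$

*Step 2.* By continuity we can choose $r$ so that
$$
\int_S\log^+\frac r\rho\,dP=1.\tag{7}
$$
Convexity gives $K_r\subset\max\{1,r/t\}K_t$ for every $t>0$. So $E=E(K_r)$ satisfies $h_E\le w_r\le\max\{1,r/t\}w_t$. Taking $t=\rho(\xi)$, we obtain
$$
\log^+\frac{h_E(\alpha)}{h_K(\alpha)}\le\log^+\frac r\rho+\frac{w_\rho(\alpha)}{h_K(\alpha)}.
$$
Integrate against $P$ and use (6) and (7). This proves the first inequality in (4).

*Step 3.* We have $P(\rho<t)\le CW(K_t)\le C_1t^q$. Also, (7) says that $\int_0^rP(\rho<t)\,dt/t=1$. Define $t_0$ by $C_1t_0^q/q=1/2$. Then $r>t_0$, and
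$$
\frac12\le\int_{t_0}^rP(\rho<t)\frac{dt}t\le CW(K_r)\log\frac r{t_0}\le CW(E)\log\frac r{t_0}.
$$
By (7), $\log(r/R)\le1$. So $K_r$ contains a point of norm $\min\{r,R\}\ge r/3$, and (3) gives $r\le6na_n$. This proves the second inequality. ∎

## 4. Coercivity on ellipsoids

Estimates of the following kind are known from the even problem [Z2, BLYZZ].

**Lemma 8.** *For $t>0$, $0<\eta<1$ and every centred ellipsoid $E$,*
$$
\frac1t\log\int_S\rho_E^t\,d\xi\le\log a_n-\sum_{k=1}^{n-1}\big(\min\{k/t,1\}-\eta\big)d_k+C(n,t,\eta).
$$

*Proof.* Use coordinates along the axes of $E$. If $t\le n$, put
$$\beta_i=(1-\eta)\big(\min\{i,t\}-\min\{i-1,t\}\big)+\eta t/n\in(0,1].$$
Then $|x|^{t-n}\le\prod|x_i|^{\beta_i-1}$. If $t>n$, put $\beta=(1,\dots,1,t-n+1)$ and use $|x|\le a_n$ on $E$.

In both cases, integration over the box containing $E$ gives $\int_E|x|^{t-n}dx\le C\prod a_i^{\beta_i}$. Moreover $\sum\beta_i=t$ and $\beta_1+\dots+\beta_k\ge\min\{k,t\}-\eta t$. Take logarithms and sum by parts. ∎

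**From here to the end of Section 6.2**, $\mu$ is a probability measure satisfying (b) or (c), and its support $\Omega$ lies in no closed hemisphere. For $\varphi\in C(\Omega)$ put
$$
T(\varphi)=\int\varphi\,d\mu\quad(p=0),\qquad T(\varphi)=\frac1p\log\int e^{p\varphi}d\mu\quad(p<0).
$$
Call $E$ *admissible* if $E=E(K\cap rB)$ for some $r>0$ and some $\Gamma$-invariant $K\in\mathcal K_o$ cut out by $\Omega$. This includes $E(K)$ itself.

**Lemma 9.** *There is $\delta\in(0,\frac12)$ such that every admissible $E$ satisfies*
$$T(\log h_E)\ge\tfrac1q\log W(E)+2\delta D(E)-C.$$

*Proof.* Put $b_k=\min\{k/q,1\}$. By Lemma 8 with $t=q$ and $\eta=\delta$, it suffices to prove
$$
T(\log h_E)\ge\log a_n-\sum_k(b_k-3\delta)d_k-C.\tag{8}
$$

*Case (c).* Let $m'$ be the exponent conjugate to $m$, and put $t=|p|m'$. Then $t<q^*$. The polar ellipsoid has radial function $1/h_E$ and semi-axes $1/a_i$. Hölder's inequality and Lemma 8 give
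$$
T(\log h_E)\ge-\frac1t\log\int_Sh_E^{-t}du-C\ge\log a_1+\sum_k\Big(\min\Big\{\frac{n-k}t,1\Big\}-\delta\Big)d_k-C.
$$
The inequality $t<q^*$ says that $k/q+(n-k)/t>1$ for $k=1$ and $k=n-1$, and hence for all $k$ in between. So $b_k+\min\{(n-k)/t,1\}\ge1+4\delta$ for small $\delta$. Since $\log a_1=\log a_n-\sum d_k$, we get (8).

*Case (b).* There are $\theta,\delta\in(0,\frac12)$ such that every $\Gamma$-invariant proper subspace $L$, of dimension $k$, has one of these properties:

- (i) $\mu\{u:\operatorname{dist}(u,L)<\theta\}\le b_k-3\delta$.
- (ii) There is a unit vector $v$, whose projection to $L$ has length at least $\theta$, with $u\cdot v\le0$ for all $u\in\Omega$ such that $\operatorname{dist}(u,L)<\theta$.

Indeed, for suitable $\theta$ and $\delta$, (i) holds near any given essential invariant subspace, by (2). Likewise (ii) holds near any given inessential one. Both properties persist when $\theta$ and $\delta$ decrease, and the invariant subspaces form a compact set.

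Let $E=E(A)$ with $A=K\cap rB$, and let $L_k$ be the span of the first $k$ axes of $E$. Then $h_E(u)\ge a_{k+1}\operatorname{dist}(u,L_k)$ for $0\le k<n$. Apply this with the largest $k$ for which the distance is at least $\theta$. We get
$$
\log h_E(u)\ge\log(\theta a_n)-\sum_{k=1}^{n-1}d_k\,\mathbf 1_{\{\operatorname{dist}(u,L_k)<\theta\}}.\tag{9}
$$
If $d_k>0$, then $L_k$ is $\Gamma$-invariant, so it satisfies (i) or (ii).

Suppose it satisfies (ii). Then $\theta a_{k+1}\,v\cdot u\le h_E(u)$ for every $u\in\Omega$. Since $x_A+E\subset K$ and $K$ is cut out by $\Omega$, the point $y=x_A+\theta a_{k+1}v$ lies in $K$. Also $|y|\le2r$. Hence $y/2$ and $x_A/2$ both lie in $A$, and their difference lies in $2nE$. Projecting to $L_k$ gives $\theta^2a_{k+1}\le4na_k$, so $d_k\le C$.

Thus, for each $k$, either $d_k\le C$ or $L_k$ satisfies (i). Integrating (9) gives (8). ∎

## 5. Approximate solutions by linking

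Let $X$ be the Banach space of $\Gamma$-invariant continuous functions on $\Omega$, with the supremum norm. For $\varphi\in X$ let
$$[\varphi]=\{x:x\cdot u\le e^{\varphi(u)}\text{ for all }u\in\Omega\}.$$
This is a $\Gamma$-invariant convex body, cut out by $\Omega$, with $o$ in its interior. It depends continuously on $\varphi$.

Define the number $N(\varphi)$ by $V_g([\varphi-N(\varphi)])=1$, and put $K_\varphi=[\varphi-N(\varphi)]$. The functional $N$ is increasing, and $N(\varphi+s)=N(\varphi)+s$ for constants $s$. Hence it is 1-Lipschitz. Also
$$
\big|N(\varphi)-\tfrac1q\log W([\varphi])\big|\le C.\tag{10}
$$
The next lemma is the variational formula of [HLYZ, HXYZ] in this notation.

**Lemma 10.** *The measure $\mu_{K_\varphi}$ is concentrated on $\{u\in\Omega:h_{[\varphi]}(u)=e^{\varphi(u)}\}$. The functional $N$ is Gateaux differentiable, with $N'(\varphi)\psi=\int\psi\,d\mu_{K_\varphi}$.*

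*Proof.* We have
$$1/\rho_{[\varphi]}(\xi)=\max_{u\in\Omega}(\xi\cdot u)e^{-\varphi(u)}.$$
Each maximizer $u$ is an outer normal at $\rho_{[\varphi]}(\xi)\xi$ and satisfies $h_{[\varphi]}(u)=e^{\varphi(u)}$. For almost every $\xi$ it is therefore unique and equal to $\alpha_{[\varphi]}(\xi)=\alpha_{K_\varphi}(\xi)$. This proves the first assertion.

For such $\xi$, the function $t\mapsto\log\rho_{[\varphi+t\psi]}(\xi)$ is $\|\psi\|$-Lipschitz and has derivative $\psi(\alpha_{[\varphi]}(\xi))$ at $0$. Dominated convergence gives
$$\frac d{dt}\Big|_{t=0}V_g([\varphi+t\psi])=\int\psi\,dC_g([\varphi],\cdot).$$
By Lemma 6, $(t,s)\mapsto V_g([\varphi+t\psi-s])$ is $C^1$. The implicit function theorem gives the formula for $N'$. ∎

Choose $u_1,\dots,u_l\in\Omega$ whose convex hull has $o$ in its interior. Let $\kappa_i$ be the invariant probability measure on the orbit $\Gamma u_i$, and put
$$\kappa=\frac{\mu+\kappa_1+\dots+\kappa_l}{l+1}.$$
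For $0<\varepsilon\le\delta$ define
$$
J(\varphi)=(1-\varepsilon)T(\varphi)+\varepsilon\int\varphi\,d\kappa,\qquad F=N-J .
$$
The constants $c,C$ below do not depend on $\varepsilon$.

The functional $J$ is concave and increasing, and $J(\varphi+s)=J(\varphi)+s$. Its derivative is the probability measure
$$J'(\varphi)=(1-\varepsilon)e^{p(\varphi-T(\varphi))}\mu+\varepsilon\kappa .$$
The oscillation of $\log h_E$ is $D(E)$. So Lemma 9 gives, for admissible $E$,
$$
J(\log h_E)\ge\tfrac1q\log W(E)+\delta D(E)-C.\tag{11}
$$

The functional $F$ is Lipschitz and Gateaux differentiable, so the chain rule holds along $C^1$ curves. By Lemma 6, $\varphi\mapsto F'(\varphi)\psi$ is continuous for each $\psi$. The signed measure $F'(\varphi)$ is $\Gamma$-invariant. Averaging test functions over $\Gamma$ shows that its norm in $X^*$ equals its total variation.

**Proposition 11.** *There is a constant $M_0$ such that, for each $\varepsilon\in(0,\delta]$, some $\varphi\in X$ satisfies*
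$$
N(\varphi)=0,\qquad J(\varphi)\le M_0,\qquad(1+\|\varphi\|)\,\big\|\mu_{[\varphi]}-J'(\varphi)\big\|_{TV}\le\varepsilon^2.\tag{12}
$$

*Proof.* Let $H$ be the space of vectors fixed by $\Gamma$. Let $\operatorname{cen}(\varphi)\in H$ be the centroid of $[\varphi]$. It is continuous in $\varphi$.

*Step 1: $F$ is bounded above on centred bodies.* Suppose $\operatorname{cen}(\varphi)=o$, and put $K=[\varphi]$ and $E=E(K)$. A body with centroid $o$ satisfies $-K\subset nK$. So (3) gives $h_E\le(n+1)h_K\le(n+1)e^\varphi$ on $\Omega$. Also $K\subset2nE$. By (10) and (11), there is a constant $M_1$ with
$$
F(\varphi)\le M_1\quad\text{whenever }\operatorname{cen}(\varphi)=o.\tag{13}
$$

*Step 2: a family of translates.* Let
$$Q=\{x:x\cdot u\le1\text{ for all }u\in\Gamma u_1\cup\dots\cup\Gamma u_l\}.$$
This is an invariant convex body, so its centroid $z_Q$ lies in $H$. For $z\in H\cap\operatorname{int}Q$, put $\varphi_z=\log h_{Q-z}\in X$. Then $[\varphi_z]=Q-z$ and $\operatorname{cen}(\varphi_z)=z_Q-z$.

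The quantity $W(Q-z)$ has a positive lower bound, and $\varphi_z\le\log\operatorname{diam}Q$. Hence $F(\varphi_z)\ge-M_0$, with $M_0$ independent of $z$ and $\varepsilon$.

Let $0<s<1$ and $Z=H\cap sQ$. If $z$ lies in the boundary $\partial Z$ relative to $H$, then $z\cdot u=s$ at some point $u$ of some orbit $\Gamma u_i$. Since $z$ is fixed by $\Gamma$, this holds on the whole orbit. There $\varphi_z\le\log(1-s)$, so
$$F(\varphi_z)\ge-C+\frac\varepsilon{l+1}\log\frac1{1-s}.$$
Fix $s$ so close to $1$ that $F(\varphi_z)>M_1$ on $\partial Z$ and $z_Q\in\operatorname{int}(sQ)$.

*Step 3: deformation.* We use the standard pseudo-gradient construction (see [R]), with Cerami's weight $1+\|\varphi\|$. Let $\eta>0$. Suppose that $(1+\|\varphi\|)\|F'(\varphi)\|>\eta$ on the closed set $Y=\{F\ge-M_0\}$.

For each $\varphi\in Y$ choose $\psi_\varphi\in X$ with $\|\psi_\varphi\|\le1+\|\varphi\|$ and $F'(\varphi)\psi_\varphi>\eta$. For $\chi$ in a neighbourhood of $\varphi$ we still have $F'(\chi)\psi_\varphi>\eta$ and $\|\psi_\varphi\|\le2+\|\chi\|$. On $X\setminus Y$ use the zero vector. A locally finite, locally Lipschitz partition of unity gives a locally Lipschitz vector field $\mathcal V$ on $X$ with
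$$\|\mathcal V(\chi)\|\le2+\|\chi\|,\qquad F'\mathcal V\ge0\text{ on }X,\qquad F'\mathcal V\ge\eta\text{ on }Y.$$
By the growth bound, its flow $\Phi_t$ exists for all $t\ge0$. Along it,
$$F(\Phi_t\varphi_z)\ge F(\varphi_z)+\eta t\qquad(z\in Z).$$

By (13), the continuous homotopy $(t,z)\mapsto\operatorname{cen}(\Phi_t\varphi_z)\in H$ has no zero with $z\in\partial Z$. At $t=0$ it is $z\mapsto z_Q-z$, which has Brouwer degree $\pm1$. So it has a zero in $Z$ for every $t$. (This is trivial if $H=\{o\}$.) Now (13) gives $-M_0+\eta t\le M_1$ for all $t\ge0$, a contradiction.

Hence some $\varphi$ satisfies $F(\varphi)\ge-M_0$ and $(1+\|\varphi\|)\|F'(\varphi)\|\le\eta$. Replace $\varphi$ by $\varphi-N(\varphi)$. This changes neither $F$ nor $F'$, and multiplies $1+\|\varphi\|$ by at most $2+|N(0)|$. Taking $\eta=\varepsilon^2/(2+|N(0)|)$ gives (12). ∎

## 6. Proof of Theorem 5

### 6.1 Uniform bounds

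Let $\varphi$ satisfy (12), and put $K_\varepsilon=[\varphi]$. Let $E$ be the admissible ellipsoid given by Lemma 7 for $K_\varepsilon$. Put $\psi=\log h_E$ and $\chi=(\psi-\varphi)^+\in X$.

By Lemma 10, $\varphi=\log h_{K_\varepsilon}$ almost everywhere for $\mu_{K_\varepsilon}$. So (4) gives $\int\chi\,d\mu_{K_\varepsilon}\le C$. A translate of $E$ lies in $K_\varepsilon\subset e^{\|\varphi\|}[0]$, so $\|\chi\|\le2\|\varphi\|+C$. By (12), it follows that $\int\chi\,dJ'(\varphi)\le C$. Concavity of $J$ now gives
$$
J(\max\{\varphi,\psi\})=J(\varphi+\chi)\le J(\varphi)+\int\chi\,dJ'(\varphi)\le C.\tag{14}
$$

*The bodies do not collapse.* Put $\ell=\frac1q\log W(E)$. By (14), (11) and monotonicity of $J$,
$$\ell+\delta D(E)\le C.$$
Since $a_1B\subset E\subset a_nB$, we have $\log a_1-C\le\ell\le\log a_n+C$. Using the second inequality in (4),
$$
\delta\log a_n=\delta D(E)+\delta\log a_1\le C-(1-\delta)\ell\le C+\tfrac1q\log\log(3+a_n).
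$$
Thus $a_n\le C$. Then (4) gives $\ell\ge-C$. Therefore $D(E)\le C$ and $a_n\ge c$, and so
$$c\le a_1\le a_n\le C.$$
By (3), $K_\varepsilon$ contains a ball $x_\varepsilon+cB$ with $|x_\varepsilon|\le C$.

*The bodies are bounded.* Let $y\in K_\varepsilon$ have maximal norm $R$.

Suppose $p=0$. Since $\Omega$ lies in no closed hemisphere, compactness gives $\theta>0$ with $\mu\{u:u\cdot v\ge\theta\}\ge\theta$ for all $v\in S$. The function $\max\{\varphi,\psi\}$ is at least $-C$ everywhere. It is at least $\log(\theta R)$ where $u\cdot y\ge\theta R$. Here $J$ is integration against a probability measure that dominates $\mu/2$, so (14) gives $R\le C$.

Suppose $p<0$, so that $q\ge n-1$. By convexity, $K_\varepsilon$ contains the tube of radius $c/2$ around the segment from $x_\varepsilon$ to $(x_\varepsilon+y)/2$. For large $R$ this gives
$$C\ge W(K_\varepsilon)\ge c\int_C^{R/2-C}t^{q-n}dt.$$
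Since $q-n\ge-1$, again $R\le C$.

### 6.2 The limit

By the Blaschke selection theorem, $K_\varepsilon\to K$ along a sequence $\varepsilon\to0$, where $K\in\mathcal K_o$ is $\Gamma$-invariant. By Lemma 6, $V_g(K)=1$ and $\mu_{K_\varepsilon}\to\mu_K$ weakly.

If $p=0$, then (12) gives $\mu_K=\mu$.

If $p<0$, let $\Omega_\varepsilon=\{u\in\Omega:h_{K_\varepsilon}(u)=e^{\varphi(u)}\}$. Its complement is $\mu_{K_\varepsilon}$-null, and $J'(\varphi)\ge\varepsilon\mu/(l+1)$. So (12) gives $\mu(\Omega\setminus\Omega_\varepsilon)\le(l+1)\varepsilon$. Multiply the signed measure in (12) by the uniformly bounded function $\mathbf 1_{\Omega_\varepsilon}h_{K_\varepsilon}^{-p}$. We obtain
$$
\big\|h_{K_\varepsilon}^{-p}\mu_{K_\varepsilon}-\tau_\varepsilon\mathbf 1_{\Omega_\varepsilon}\mu\big\|_{TV}\le C\varepsilon,\qquad\tau_\varepsilon=(1-\varepsilon)e^{-pT(\varphi)}.
$$
Comparing total masses shows that $\tau_\varepsilon\to\tau_0=\int h_K^{-p}d\mu_K$. This is positive, because $\mu_K\{h_K=0\}=0$ by (1). Hence $h_K^{-p}\mu_K=\tau_0\mu$.

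It remains to see that $K$ is cut out by $\Omega$. Let $x\cdot u\le h_K(u)$ for all $u\in\Omega$, and let $x_0\in\operatorname{int}K$. For $0<t<1$, the point $(1-t)x+tx_0$ satisfies these inequalities with a uniform positive margin. It therefore lies in $K_\varepsilon$ for all small $\varepsilon$ in the sequence, and so in $K$. Letting $t\to0$ gives $x\in K$.

This proves Theorem 5 when $\mu$ is not concentrated on a closed hemisphere, since (a) then implies (b).

### 6.3 Measures concentrated on a closed hemisphere

We use a reflection device of the kind used in [BBCY]. Assume (a) or (c). Then $\Omega=\operatorname{supp}\mu$ spans $\mathbb R^n$. So the closed convex cone
$$\mathcal C=\{y:y\cdot u\ge0\text{ for all }u\in\Omega\}$$
is nonzero and contains no line. Let $v$ be the point of $\operatorname{conv}(\mathcal C\cap S)$ nearest to $o$. Then $v\in\mathcal C\setminus\{o\}$, $v$ is fixed by $\Gamma$, and $v\cdot y>0$ for all $y\in\mathcal C\setminus\{o\}$.

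Let $\sigma$ be the reflection in $v^\perp$. It commutes with $\Gamma$. Put $\Gamma'=\Gamma\cup\sigma\Gamma$ and $\mu'=\mu+\sigma_*\mu$. Let $g'$ be the $\sigma$-invariant weight that equals $g$ where $\xi\cdot v\ge0$.

Since $\mathcal C\cap\sigma\mathcal C=\{o\}$, the measure $\mu'$ is not concentrated on a closed hemisphere. It satisfies (a) or (c) for $\Gamma'$. By the case already proved, there is a $\Gamma'$-invariant $K'$ with
$$V_{g'}(K')=2V_0,\qquad h_{K'}^{-p}C_{g'}(K',\cdot)=\tau\mu'.$$

Put $K=K'\cap\{x\cdot v\ge0\}$ and $\mu_1=h_K^{-p}C_g(K,\cdot)$. On $\{\xi\cdot v>0\}$, the functions $\rho$, $\alpha$ and $h\circ\alpha$ are the same for $K$ and $K'$. On $\{\xi\cdot v<0\}$ we have $\rho_K=0$. Therefore $V_g(K)=V_0$ and
$$\mu_1+\sigma_*\mu_1=\tau(\mu+\sigma_*\mu).$$

If $u$ is an outer normal of $K'$ at a point $x$ with $x\cdot v>0$, then $(x-\sigma x)\cdot u\ge0$, so $u\cdot v\ge0$. Thus $\mu_1$, like $\mu$, is concentrated on $\{u\cdot v\ge0\}$. Restricting the last identity to $\{u\cdot v>0\}$ and to $v^\perp$ gives $\mu_1=\tau\mu$. Theorem 5 is proved. ∎

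## 7. The position of the origin, and sharpness

*Proof of the last assertion of Theorem 2.* Suppose $o\in\partial K$. Since $K$ is cut out by $\Omega$, we have $h_K(u_0)=0$ for some $u_0\in\Omega$. Let $\omega_r=\{u:|u-u_0|<r\}$. Then $h_K\le Cr$ on $\omega_r$.

If $\rho_K(\xi)>0$ and $\alpha_K(\xi)\in\omega_r$, then $\xi\cdot u_0\le0\le\xi\cdot\alpha_K(\xi)$, so $|\xi\cdot u_0|\le r$. Fix $t>0$. Use the first integral in (1) where $\rho_K\le t$ and the second where $\rho_K>t$. This gives
$$\mu(\omega_r)\le Ct^qr+C_t\,r\,S_K(\omega_r\setminus\{u_0\}).$$
Divide by $r$, let $r\to0$, and then let $t\to0$. We get $\mu(\omega_r)=o(r)$, contrary to the hypothesis. ∎

The next result shows that, for $q<n$, the constant in (2) cannot be improved by allowing non-symmetric tight solutions.

**Proposition 12.** *Let $0<q<n$ and let $K$ be tight. If $\mu=\widetilde C_q(K,\cdot)$ is concentrated on $L\cup L^\perp$ for a proper subspace $L$, then (2) holds for $L$.*

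*Proof.* By tightness, $K$ is the product of a body in $L$ and a body in $L^\perp$, and $\mu(L\cap S)<\mu(S)$. Let $k=\dim L$ and let $x_L$ be the projection of $x$ to $L$. Apply the divergence theorem to $|x|^{q-n}x_L$, whose flux through small spheres about $o$ tends to zero. By (1),
$$
n\mu(L\cap S)=\int_K\Big(k-(n-q)\frac{|x_L|^2}{|x|^2}\Big)|x|^{q-n}dx<kW(K)=\frac kq\,n\mu(S).\qquad∎
$$

Finally, Theorems 1 and 2 and Corollary 3 become false if one requires $o\in\operatorname{int}K$.

**Proposition 13.** *Let $n\ge3$ and $q>0$. There is a measure with bounded density, not concentrated on a closed hemisphere, that is not $\widetilde C_q(K,\cdot)$ for any $K$ with $o\in\operatorname{int}K$.*

*Proof.* Let $v_0,\dots,v_n\in S$ be the vertices of a regular simplex. Let $U_i$ be a closed cap about $v_i$, of small radius depending only on $n$. For $0<\varepsilon<\frac12$, let $\mu$ have density $\varepsilon$ on $U_0$, density $1$ on the other caps, and density $0$ elsewhere. Suppose $\mu=\widetilde C_q(K,\cdot)$ with $o\in\operatorname{int}K$. The constants below are independent of $\varepsilon$.

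*Lower bound for an area.* By (1), $S_K$ is absolutely continuous and concentrated on the caps. Since $\int u\,dS_K=o$, each cap carries a fraction at least $c$ of $S_K(S)$. By Cauchy's projection formula, all hyperplane projections of $K$ have comparable volumes. Hence $a_n\le Ca_1$ for $E(K)$, and $W(K)$ is comparable to $a_n^q$. It is also comparable to $\mu(S)$, and hence to $1$. So $K\subset CB$, and $\Sigma=\nu_K^{-1}(U_0)$ has area at least $c$.

*Upper bound for the same area.* The set $\Sigma$ projects injectively to $v_0^\perp$, with Jacobian at least $\frac12$. So, for $\eta,\gamma>0$ and every unit vector $\zeta\perp v_0$,
$$
\mathcal H^{n-1}(\Sigma\cap\eta B)\le C\eta^{n-1},\qquad\mathcal H^{n-1}(\Sigma\cap\{|x\cdot\zeta|<\gamma\})\le C\gamma.\tag{15}
$$

Parametrize $U_0$ by the directions of $v_0+y$, with $y$ in a ball $\Delta\subset v_0^\perp$. Put $\hat h(y)=h_K(v_0+y)$, a positive convex function. For almost every $y$ there is a unique point $x(y)\in\partial K$ with this normal, and $\partial_\zeta\hat h(y)=x(y)\cdot\zeta$. These points cover almost all of $\Sigma$, because $S_K$ is absolutely continuous. By (1), if $|x(y)|>\eta$ and $\hat h(y)>t/2$ on a Borel set $Y\subset\Delta$, then
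$$
\mathcal H^{n-1}(x(Y))\le C_\eta\,\varepsilon\,|Y|/t.\tag{16}
$$

For $t\le1$, splitting (1) at $|x|=t^{1/(n+q)}$ gives $\mu\{h_K\le t\}\le Ct^a$, where $a=q/(n+q)$. So the convex set $\Delta_t=\{y\in\Delta:\hat h(y)\le t\}$ has volume at most $C\min\{1,t^a/\varepsilon\}$. By John's theorem it lies in a slab of $v_0^\perp$ of width
$$s_t=C\min\{1,t^a/\varepsilon\}^{1/(n-1)}.$$

Since $n\ge3$, we can choose $\zeta\perp v_0$ parallel to this slab. On each line parallel to $\zeta$, convexity shows that the set where $\hat h\le t$ and $|\partial_\zeta\hat h|\ge\gamma$ has length at most $2t/\gamma$. So this set has volume at most $Cs_tt/\gamma$.

By (15) and (16), the part of $\Sigma\setminus\eta B$ where $t/2<\hat h\le t$ has area at most $C\gamma+C_\eta\varepsilon s_t/\gamma$. Take $\gamma=\sqrt{\varepsilon s_t}$ and sum over the dyadic values $t\le C$. We obtain
$$
c\le\mathcal H^{n-1}(\Sigma)\le C\eta^{n-1}+C_\eta\sqrt\varepsilon\,\log(1/\varepsilon).
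$$
This fails if first $\eta$ and then $\varepsilon$ is chosen small. ∎
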